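\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\I}{i}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\calT}{{\mathcal T}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Teich}{Teichm\"uller }

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Fatou's theorem and the Thurston compactification]
{Fatou's Theorem Fails in the Thurston Compactification of Teichm\"uller Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct holomorphic disks in \Teich space for which almost no radius
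converges in the Thurston compactification. Almost all of their boundary values
in the Bers compactification have non-uniquely ergodic ending laminations.
Thus the theorem of Kerckhoff, Masur and Smillie does not extend from \Teich
disks to holomorphic disks. Such disks exist for the sphere with nine punctures
and for all closed surfaces of genus at least six.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the boundary values of a holomorphic map $f$ from the unit
disk $\D$ to the \Teich space $\calT(\Sigma)$ of a surface of finite type. The
Bers embedding makes $\calT(\Sigma)$ a bounded domain, so Fatou's theorem
provides radial limits in the Bers compactification almost everywhere. Does the
same hold in the Thurston compactification, and are the limits at infinity almost
all uniquely ergodic? For \Teich disks both answers are yes, by the theorem of
Kerckhoff, Masur and Smillie \cite{KMS} together with Masur's theorem on the
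convergence of rays \cite{Masur}. To our knowledge, neither question has been
decided for general holomorphic disks. We answer both in the negative.

Call $f$ \emph{wild} if, for almost every $\zeta\in\partial\D$, as $r\to1$,
\begin{enumerate}
\item[(i)] $f(r\zeta)$ has no limit in the Thurston compactification, and
\item[(ii)] $f(r\zeta)$ converges to a point of the Bers boundary whose ending
lamination is minimal, filling and not uniquely ergodic.
\end{enumerate}

\begin{introthm}\label{Thm:A}
Let $S$ be the sphere with nine punctures. Every holomorphic map
$\D\to\calT(S)$ is a locally uniform limit of wild maps with the same value
at the origin.
\end{introthm}

Passing to branched covers gives examples on closed surfaces.

\begin{introthm}\label{Thm:B}
For every closed surface $\Sigma$ of genus at least six, there is a wild
holomorphic map $\D\to\calT(\Sigma)$.
\end{introthm}

Earlier results point the other way. The closest is due to Shiga \cite{Shiga},
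who showed that almost no boundary value of a holomorphic disk has an accidental
parabolic. Kaimanovich and Masur \cite{KM} proved that non-elementary random
walks on the mapping class group converge to uniquely ergodic laminations.
Individual \Teich rays without a limit were found by Lenzhen \cite{Lenzhen},
and examples with minimal foliations are given in \cite{LLR,CMW}, but such rays
have measure zero in every \Teich disk.

Miyachi \cite{Miyachi} showed that Demailly's pluriharmonic measure on the Bers
boundary is carried by the uniquely ergodic points. Theorem~\ref{Thm:A} implies
that the remaining points are nevertheless not negligible in pluripotential theory.

\begin{introthm}\label{Thm:C}
In the Bers boundary of the sphere with nine punctures, the points with minimal,
filling and non-uniquely ergodic ending lamination form a non-pluripolar subset
of $\C^6$.
\end{introthm}

We do not claim that the numbers nine and six are optimal. In particular, closed
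surfaces of genus two to five are not covered here.

\medskip

We construct a random path that travels along holomorphic curves, and then turn
it into one disk by the method of Poletsky \cite{Poletsky} and Bu--Schachermayer
\cite{BS}. Between the steps of the path, a chain of six pants curves is short.
A step is a Brownian motion in the \Teich space of one four-holed sphere. It
produces a curve with a wider collar at the expense of the neighboring collars,
and an outer function lets us replace this random expense by its mean
(Proposition~\ref{Prop:Move}). The two halves of the chain take turns
dominating the length spectrum, which makes the path oscillate. Alternating
growth is also the source of non-unique ergodicity in \cite{Gabai,LLR}.

The main obstacle is Shiga's theorem, which prevents a fixed curve from keeping
the halves apart. The two middle curves must be replaced again and again. After
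each replacement one half has to catch up with the other, or else the two will
mix, and catching up uses collar width. We exhibit a cycle of steps that gains
$19$ units of width and needs, on average, only $18$ units for catching up.

\subsection{Notation}
A \emph{curve} is an isotopy class of essential, non-peripheral simple closed
curves, and $\I(\cdot,\cdot)$ is the geometric intersection number. We write
$\ell_X$ for hyperbolic length on $X$, and $|\delta|$ for the length of $\delta$
in a fixed reference metric. Constants in $O(\cdot)$, $\lesssim$ and $\asymp$
depend only on the topology and the reference metrics. The circle has measure
one. From now on $S$ is the sphere with nine punctures.

\section{Background}

\subsection{The two boundaries}
It will be enough to make a ratio of two lengths oscillate.

\begin{lemma}\label{Lem:Criterion}
Let $f\colon\D\to\calT(\Sigma)$ be holomorphic. Suppose that for almost every
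$\zeta$ there are multicurves $\alpha,\beta$ such that
$\ell_{f(r\zeta)}(\beta)/\ell_{f(r\zeta)}(\alpha)$ has lower limit at most $1/2$
and upper limit at least $2$ as $r\to1$. Then $f$ is wild.
\end{lemma}

\begin{proof}
We begin with Shiga's argument. For a non-peripheral element of $\pi_1(\Sigma)$,
the function $\operatorname{tr}^2-4$ is bounded, holomorphic and nowhere zero on
the Bers slice. So its composition with $f$ has non-zero boundary values almost
everywhere. Hence almost every radial limit of $f$ has no accidental parabolics.
The oscillation shows that it is not an interior point. It therefore has a
minimal filling ending lamination $\lambda$ \cite{Bonahon}.

If a sequence converges to a point of the Bers boundary and also to $[\mu]$ in
the Thurston boundary, then the support of $\mu$ lies in the ending lamination
\cite{Brock}. Thus every accumulation point $[\mu]$ of the radius has support
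$\lambda$, and so crosses $\alpha$ and $\beta$. One accumulation point has
$\I(\mu,\beta)/\I(\mu,\alpha)\le1/2$, and for another this ratio is at least $2$.
This gives (i) and (ii).
\end{proof}

\subsection{Covers and lengths}
A \emph{cover} $\pi\colon\Sigma\to S$ will mean a branched cover of the
compactified surfaces in which all ramification points and all punctures of
$\Sigma$ lie over punctures, and every unramified preimage of a puncture is a
puncture. It induces a holomorphic, distance non-increasing map
$\pi^*\colon\calT(S)\to\calT(\Sigma)$.

Non-zero measured foliations lift to non-zero measured foliations, and lifting is
piecewise linear in train track coordinates. Intersection number is Lipschitz in
these coordinates \cite{Rees,LS}, and finitely many intersection numbers give a
piecewise linear embedding of the space of measured foliations \cite{FLP}. Hence
there is a finite set $\mathcal C$ of curves on $S$ such that
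\begin{equation}\label{Eq:Lipschitz}
|\I(\pi^*\mu,\delta)-\I(\pi^*\mu',\delta)|\lesssim
|\delta|\max_{\gamma\in\mathcal C}|\I(\mu,\gamma)-\I(\mu',\gamma)|
\end{equation}
for all measured foliations $\mu,\mu'$ on $S$ and all curves $\delta$ on $\Sigma$.

We use two facts about hyperbolic length. It changes by a factor of at most
$e^{2d}$ over \Teich distance $d$ \cite{Wolpert}. Also, by \cite{LRT},
\begin{equation}\label{Eq:Marking}
\ell_X(\mu)\asymp\sum_\delta\ell_X(\bar\delta)\,\I(\mu,\delta).
\end{equation}
Here $\delta$ runs over a short marking of $X$, and $\delta\mapsto\bar\delta$
exchanges each pants curve with its transversal.

\subsection{Assembling disks}
Regard $\calT(S)$ as a bounded domain in $\C^6$. A \emph{closed disk} is a
holomorphic map from a neighborhood of $\overline\D$ to $\calT(S)$. For an open
set $V$, let $\omega(X,V)$ be the supremum of the measure of
$\partial\D\cap f^{-1}(V)$ over closed disks with $f(0)=X$.

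\begin{theorem}[\cite{Poletsky,BS}]\label{Thm:Poletsky}
The function $\omega(\cdot,V)$ is plurisuperharmonic.
\end{theorem}

If $V$ is non-empty and $\Mod(S)$--invariant, then $\omega(\cdot,V)\equiv1$.
Indeed, this bounded function descends to the moduli space of nine labeled
points, which is the complement of finitely many hyperplanes in $\C^6$. It
extends across them and is therefore constant.

\begin{proposition}\label{Prop:Assemble}
Let $U_n$, $n\ge n_0$, be non-empty open sets with
$\omega(\cdot,U_{n+1})>1-\epsilon_n$ on $U_n$, where $\sum\epsilon_n<\infty$.
Then every holomorphic $f_0\colon\D\to\calT(S)$ is a locally uniform limit of
holomorphic maps $f$ with $f(0)=f_0(0)$ and the following property. There are
radii $r_n\to1$ such that, for almost every $\zeta$, some $\phi\in\Mod(S)$
satisfies $f(r_n\zeta)\in\phi U_n$ for all large $n$.
\end{proposition}

\begin{proof}
We iterate the construction behind Theorem~\ref{Thm:Poletsky}. At step $n$ we have
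a closed disk $f_n$ and finitely many disjoint closed arcs $I\subset\partial\D$,
with labels $\phi_I\in\Mod(S)$, such that $f_n(I)\subset\phi_IU_n$. We start with
$f_0(rz)$, for $r$ near $1$, and no arcs.

Put $V_I=\phi_IU_{n+1}$. Add unlabeled arcs until the total measure exceeds
$1-\epsilon_n$, and put $V_I=\Mod(S)U_{n+1}$ for these. For each $\zeta_0\in I$
there is a closed disk $f_n(\zeta_0)+k(v)$, with $k(0)=0$, whose boundary lies in
$V_I$ on a set of measure greater than $1-\epsilon_n$. The same $k$ works at
nearby points. Subdivide the arcs so that one $k$ works on each piece, and set
$k(\zeta,v)=k(\rho(\zeta)v)$. Here $\rho\colon\partial\D\to[0,1]$ is continuous,
equals $1$ on nearly all of each piece, and vanishes outside the interiors of the
pieces.

Approximate $k(\zeta,v)$ uniformly on $\partial\D\times\overline\D$ by a finite
sum $P(\zeta,v)=\sum_{m\ge1}a_m(\zeta)v^m$ with Laurent polynomial coefficients.
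Define
$$
f_{n+1}(z)=f_n(z)+P(z,e^{i\theta}z^N).
$$
For large $N$ the last term is a polynomial vanishing at $0$, and it tends to zero
locally uniformly in $\D$. For $|z|$ near $1$ and $|v|\le1$ we have
$f_n(z)+P(z,v)\in\calT(S)$. Hence $f_{n+1}$ is a closed disk.

Averaging over $\theta$, we can choose $\theta$ so that
$\bigcup_I\big(I\cap f_{n+1}^{-1}(V_I)\big)$ has measure greater than
$1-3\epsilon_n$. In this set choose new labeled arcs of total measure greater
than $1-3\epsilon_n$, retaining the old label wherever there was one.

Choose $r_n$ so close to $1$ that $f_n(r_nI)\subset\phi_IU_n$ for the labeled
arcs. Make all later changes on $|z|\le r_n$ so small that the limit $f$ exists,
takes values in $\calT(S)$ and satisfies the same inclusions. By the
Borel--Cantelli lemma, almost every $\zeta$ is labeled at all large steps. Its
label is then eventually constant.
\end{proof}

\subsection{A chain of curves}
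For $w\in\C^6$ with all $h_j=\re w_j$ positive, consider the sphere punctured at
$$
0,\ z_1,\dots,z_7,\ \infty,\qquad z_j/z_{j+1}=e^{-w_j}.
$$
This family lifts to an open holomorphic map $w\mapsto X(w)\in\calT(S)$. Let
$\gamma_j$ be a circle about $0$ separating $z_j$ from $z_{j+1}$. We call $h_j$
its \emph{height}. Adding $2\pi i$ to $w_j$ performs a Dehn twist about
$\gamma_j$. A \emph{multitwist of size $W$} is a product of powers of these six
twists, with exponents at most $W$ in absolute value. It changes $|\delta|$ by a
factor $O(1+W)$.

Let $Y_j$ be the four-holed sphere containing $\gamma_j$ in the complement of the
other five curves. Put
$$
L=Y_1\cup Y_2,\quad L^+=L\cup Y_3,\qquad R=Y_5\cup Y_6,\quad R^+=R\cup Y_4.
$$
Then $\gamma_3$ separates $L$ from $R^+$, and $\gamma_4$ separates $L^+$ from $R$.
The inversion $z\mapsto1/z$ exchanges $j$ with $7-j$. We state results for
$j\le3$ and use their mirror images for $j\ge4$.

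A \emph{position} is a pair $(\phi,w)$ with $\phi\in\Mod(S)$ and
$|\im w_j|<2\pi$. It represents the point $\phi X(w)$. To a position we attach the
function
$$
F(\delta)=\big(\I(\gamma_1,\phi\delta),\ \I(\gamma_6,\phi\delta)\big)\in\R^2.
$$
Replacing $\phi$ by $\phi\psi$ replaces $F$ by $F\circ\psi$. For a subsurface $Z$,
let $\|F\|_Z$ be the supremum of $|F(\delta)|/|\delta|$ over the curves in $Z$,
including its boundary curves. For a curve $\mu$, define $\|\mu\|_Z$ in the same
way using $\I(\mu,\cdot)$. This is comparable to the length of the arcs or
interior curve that $\mu$ determines in $Z$, with endpoints free to move on
$\partial Z$.

\section{An Estimate for Intersection Numbers}

Identify the interior of $Y_j$ with the pillowcase $(\R^2/\Z^2)/\pm$ minus its
four corners. We arrange that $\gamma_j$ has direction $(1,0)$, that
$\gamma_{j+1}$ corresponds to the corner $(0,0)$, and that $\gamma_{j-1}$ (or the
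puncture $0$, if $j=1$) corresponds to $(0,\frac12)$. Consider
\begin{equation}\label{Eq:Matrix}
g=\begin{pmatrix}d&b\\c&a\end{pmatrix}\in\mathrm{SL}_2(\Z),\qquad
c\ne0,\quad|a|\le|c|,\quad\text{$b$ even if $j\ne1$}.
\end{equation}
This matrix fixes the corners that correspond to boundary curves. It defines a
mapping class $\hat g$ supported in $Y_j$, which we interpolate to the identity in
the boundary collars using a bounded amount of twisting.

Up to a small error, $\hat g$ has rank one on intersection numbers.

\begin{lemma}\label{Lem:RankOne}
There is a function $\chi$ with $0\le\chi(\delta)\lesssim|\delta|$ and the
following property. Let $Z\supset Y_j$ be one of $L,L^+,S$. For every curve $\mu$
and every curve $\delta$ in $Z$,
$$
\I(\mu,\hat g\delta)=\chi(\delta)\,\I(\mu,\hat g\gamma_j)
+O\big(\|\mu\|_Z\,|\delta|\big).
$$
The constants do not depend on $g$.
\end{lemma}

\begin{proof}
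Each essential arc or interior curve in $Y_j$ has a primitive direction $v$. Assign
the vector $v/2$ to an arc joining different corners. Assign $v$ to a curve, or to
an arc returning to the same corner. Let $v_l$ be the vectors obtained from
$\mu\cap Y_j$, and $v'_m$ those obtained from $\delta\cap Y_j$. Then
$\sum|v_l|\asymp\|\mu\|_{Y_j}$ and $\sum|v'_m|\lesssim|\delta|$. A curve in $Y_j$
with primitive direction $v$ meets $\mu$ exactly
\begin{equation}\label{Eq:Seminorm}
N_\mu(v)=2\sum_l|\det(v_l,v)|
\end{equation}
times. We claim that
\begin{equation}\label{Eq:Arcs}
\I(\mu,\hat g\delta)=\sum_mN_\mu(gv'_m)+O\big(\|\mu\|_Z|\delta|\big).
\end{equation}

Two arcs with vectors $v,v'$ have intersection number $2|\det(v,v')|+O(1)$, as one
sees from their straight representatives in the torus. Summing over all pairs gives
the lower bound. For the upper bound, draw $\mu\cap Z$ and $\delta$ so that they
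are straight in $Y_j$ away from the boundary collars, with all boundary twisting
pushed into those collars. The portions outside the straight region have lengths
$O(\|\mu\|_Z)$ and $O(|\delta|)$. Applying $\hat g$ keeps the straight arcs of
$\delta$ straight and adds only bounded twisting to each strand in a collar. So
the remaining portions can be drawn with $O(\|\mu\|_Z|\delta|)$ crossings. This
proves \eqref{Eq:Arcs}.

Finally, write $v'_m=(x_m,y_m)$. Then
$$
gv'_m=\Big(x_m+\frac ac\,y_m\Big)(d,c)-\Big(\frac{y_m}c,0\Big).
$$
Since $N_\mu(d,c)=\I(\mu,\hat g\gamma_j)$, we can take
$\chi(\delta)=\sum_m|x_m+ay_m/c|$.
\end{proof}

\section{Holomorphic Moves}

Let $s$ be a large parameter, put $\Lambda=\exp(s^{1/4})$, and fix a large
absolute constant $h_*$. A \emph{move} is a random operation that either fails or
takes a position representing $X$ to a position representing $X'$. We require that
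\begin{equation}\label{Eq:Super}
u(X)\ge\E\big[u(X')\,\mathbf 1_{\text{success}}\big]
\end{equation}
for every bounded plurisuperharmonic function $u\ge0$ on $\calT(S)$. This holds
if $X'$ is the limit of the image of a stopped Brownian path under a holomorphic
map. Indeed, $u$ is a supermartingale along that path, and it is lower
semicontinuous.

The simplest move \emph{lowers} a height $h_j\le s^2$ to a prescribed positive
value. Run Brownian motion in the coordinate $w_j$ until its real part has that
value. The change in $\im w_j$ has a Cauchy distribution of scale at most $s^2$.
We declare failure if it exceeds $\Lambda$ in absolute value, which has
probability $O(s^2/\Lambda)$. On success, $\phi$ is composed with a multitwist of
size $O(\Lambda)$.

The next move raises a height. Put $\nu_1=3$ and $\nu_2=\nu_3=2$. Also put
$\kappa_1=\kappa_2=0$ and $\kappa_3=6/17$. Statements about $h_{j-1}$ are to be
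omitted when $j=1$.

\begin{proposition}\label{Prop:Move}
Let $j\le3$ and $s\le t\le100s$. Suppose that all heights of $(\phi,w)$ lie in
$[h_*,s^2]$, and that
$$
h_{j-1}\ge t+s/2,\qquad h_{j+1}\ge(1+\kappa_j)t+s/2.
$$
Then there are a move, denoted $(j,t)$, and a random variable $G\ge0$ with the
following properties.
\begin{enumerate}
\item The move fails with probability $O(s^{-1/2})$, and
$$
\E G=t+O(1),\qquad\E G^2\lesssim(h_j+s)^2.
$$
\item On success, up to errors $O(1)$, the height $h_j$ increases by $\nu_jt$,
the height $h_{j-1}$ decreases by $t$, the height $h_{j+1}$ changes by
$-t+\kappa_j(G-t)$, and the other heights are unchanged.
\item On success, $\phi$ is replaced by $\phi\psi$, and the move is either
\emph{idle} or \emph{active}. If it is idle, $G=0$ and $\psi$ is a multitwist of
size $O(\Lambda)$. If it is active, $\psi=\hat g\psi_0$, where $g$ is as in
\eqref{Eq:Matrix} and $\psi_0$ is such a multitwist. In that case $G\ge2\sqrt s$,
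and $\gamma'=\hat g\gamma_j$ satisfies
\begin{equation}\label{Eq:Active}
2\log|\gamma'|=G+O(s^{1/4}),\qquad
|F(\gamma')|\ge\Lambda^{-2}|\gamma'|\,\|F\|_{Y_j}.
\end{equation}
\item The move is idle with probability $O(h_j/s)$ and active with probability
$O(s/h_j)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\wp$ be the Weierstrass function of $\Z+\tau\Z$, and put
$$
A=\wp\big(\tfrac{1+\tau}2\big)-\wp\big(\tfrac\tau2\big),\qquad
B=\wp\big(\tfrac12\big)-\wp\big(\tfrac\tau2\big),\qquad C=B-A.
$$
These are nowhere vanishing forms of weight two for $\Gamma(2)$, and
$\mathrm{SL}_2(\Z)$ permutes them up to sign. For $\im\tau\ge1/2$ we have
$|A|\asymp e^{-\pi\im\tau}$ and $|B|\asymp|C|\asymp1$. Now let $c,d$ be coprime.
On the horocycle $\im\tau/|c\tau+d|^2=y\ge1$, set
$$
G=-2\log|c\tau+d|\ge0.
$$
On this horocycle, one of $\log|A|,\log|B|,\log|C|$ equals $G-\pi y+O(1)$, and the
other two equal $G+O(1)$. We call the exceptional function the \emph{type} of the
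cusp $-d/c$. Types $A$ and $B$ are \emph{admissible}, and so is type $C$ if $j=1$.
Thus there are $\nu_j$ admissible types.

Rescale the sphere so that $z_j=A(\tau_0)$ and $z_{j+1}=B(\tau_0)$, where
$|\re\tau_0|\le1$ and $y_0=\im\tau_0=h_j/\pi+O(1)$. Put $y=y_0+\nu_jt/\pi$. Remove
from the upper half plane the closed horoballs of level $y$ at the admissible
cusps, and those of level $e^s$ at the other cusps. What remains is a simply
connected domain $\Omega$ that is relatively compact modulo $\Gamma(2)$. Run
hyperbolic Brownian motion $\tau_r$ from $\tau_0$ until its exit time $T$ from
$\Omega$. Then $\E T<\infty$. The random variable $G$ is the value of the function
above at $\tau_T$.

\subsection*{Step 1: The moments of $G$}
We have $\log\im\tau_r=\log y_0+W_r-r/2$ for a standard Brownian motion $W$. The
function $\log(|A|\im\tau)$ is bounded on $\Omega$, so optional stopping applies
to the harmonic function $\log|A|$. The same is true for $B$ and $C$. Let $p_D$ be
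the probability of exiting at type $D$, and let $y_D$ be the corresponding level.
Then
\begin{equation}\label{Eq:Balance}
\E G=\pi y_Dp_D-\pi y_0\mathbf 1_{D=A}+O(1),\qquad D=A,B,C.
\end{equation}
In particular $\E G\le\pi y+O(1)$, and an inadmissible exit has probability
$O(s^2e^{-s})$. Summing \eqref{Eq:Balance} over the admissible types gives
$\E G=t+O(1)$.

Also $G=\log(y_D/y_0)+T/2-W_T$, where $D$ is the exit type. It follows that
$\E T\lesssim y+s$. This bound holds for every starting point in $\Omega$: move the
point into $\im\tau\ge1/2$ by $\mathrm{SL}_2(\Z)$, which only permutes the types,
and repeat the argument with $y_0\le e^s$. The Markov property now gives
$\E T^2\lesssim(y+s)^2$. Since $\E W_T^2=\E T$, the bound on $\E G^2$ follows.

\subsection*{Step 2: The family of surfaces}
Write $\E_\tau$ for expectation with starting point $\tau$. Let $q$ be the
holomorphic function on $\Omega$ with $q(\tau_0)=0$ and
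$\re q(\tau)=\E_\tau G-\E G$. Keep the punctures $0$ and $\infty$ fixed, and put
$z_j(\tau)=A(\tau)$, $z_{j+1}(\tau)=B(\tau)$ and
$$
z_l(\tau)=
\begin{cases}
z_l\,e^{(1+\kappa_j)q(\tau)},&l>j+1,\\[2pt]
z_l\,\dfrac{A(\tau)B(\tau)}{A(\tau_0)B(\tau_0)}\,e^{-q(\tau)},&l<j.
\end{cases}
$$
By optional stopping, $\log\max(|A(\tau)|,|B(\tau)|)\le\E_\tau G+O(1)$. Hence
\begin{align*}
\log\frac{|z_{j+2}(\tau)|}{\max(|A|,|B|)}
&\ge h_{j+1}-(1+\kappa_j)t+\kappa_j\E_\tau G-O(1),\\
\log\frac{\min(|A|,|B|)}{|z_{j-1}(\tau)|}&\ge h_{j-1}-t-O(1).
\end{align*}
Both right sides are at least $s/3$, so the nine points remain distinct. The
family therefore lifts to a holomorphic map $\Omega\to\calT(S)$ sending $\tau_0$ to
$\phi X(w)$.

The real and imaginary parts of the martingale $q(\tau_r)$ have equal quadratic
variation. So it converges to a limit $q_T$ with $\E|q_T|^2\lesssim s^4$. The path
in $\calT(S)$ converges as well, and \eqref{Eq:Super} holds.

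At the exit, the two displayed inequalities are equalities up to $O(1)$. If the
type is $A$ or $B$, ordering the punctures by modulus gives the heights in (2). If
$j=1$, we may first translate either member of the closest pair among $0,A,B$ to
the origin. This gives (2) for type $C$ too.

\subsection*{Step 3: The change of marking}
The map $v\mapsto z=\wp(v)-\wp(\tau/2)$ identifies the pillowcase of $\Z+\tau\Z$
with our sphere. Near the corners $0$ and $\tau/2$ it has the forms
$$
z\sim v^{-2},\qquad z\sim AB\,(v-\tau/2)^2.
$$
Transport the marking of $Y_j$ by the real linear maps sending $(1,\tau_0)$ to
$(1,\tau)$. Transport the markings of its complementary components by the
similarities in Step~2. The linear maps fix the real direction. In the coordinate
$v$, the complementary components turn through angles $O(|\im q|)$. So these
markings are joined by $O(1+|\im q|)$ twists in the collars.

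Suppose that the exit is admissible. If $c=0$, the change of marking is a
multitwist of size $O(1+|q_T|+|\tau_T|)$. If $c\ne0$, complete $(c,d)$ to a matrix
$g$ as in \eqref{Eq:Matrix}. This is possible because types $A$ and $B$ are exactly
those with $d$ odd. Dividing the lattice by $c\tau_T+d$ rotates it through a
bounded angle and gives it the parameter
$$
\frac{a\tau_T+b}{c\tau_T+d}=\frac ac-\frac1{c(c\tau_T+d)}.
$$
Put $k=|c(c\tau_T+d)|^{-1}\ge y$. It takes $O(k)$ twists about $\gamma_j$ to make
the real part of this parameter bounded. Hence $\psi=\hat g\psi_0$, where $\psi_0$
is a multitwist of size $O(1+|q_T|+k)$.

\subsection*{Step 4: Success}
Let $N$ be the sum of the seminorms \eqref{Eq:Seminorm} for $\phi^{-1}\gamma_1$ and
$\phi^{-1}\gamma_6$. A supporting functional at its maximum on the unit circle
gives a unit vector $v_0$ with
$$
N(v)\gtrsim\|F\|_{Y_j}\,|\det(v,v_0)|.
$$
Let $\xi\in\R\cup\{\infty\}$ be the value of $-d/c$ for which $(d,c)$ is parallel to
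$v_0$. Declare the move successful if
\begin{itemize}
\item the exit is admissible and $|q_T|\le\Lambda$,
\item $\tau_T$ has spherical distance at least $1/\Lambda$ from $\xi$ and from
$\infty$, and
\item either $c=0$, or $|c|\ge e^{\sqrt s}$ and $k\le\Lambda$.
\end{itemize}
Call it idle if $c=0$ and active otherwise. In the active case we have
$G=2\log|c|+2\log k$ and $|\tau_T+d/c|\le e^{-2\sqrt s}$. Thus $-d/c$ has spherical
distance at least $1/(2\Lambda)$ from $\xi$ and from $\infty$. Since
$|\gamma'|\asymp|c|+|d|$, this proves (3).

By Steps~1 and~2 and the harmonic measure of a half disk, the first two conditions
fail with probability $O(s^2/\Lambda)$. For the third, put
$m_{c,d}=y_0/|c\tau_0+d|^2$. Comparison with an integral gives
$$
\sum_{0<c\le Q}\ \sum_{d\in\Z}m_{c,d}\lesssim\sum_{0<c\le Q}\frac1c\lesssim\log Q
\qquad(Q\ge2).
$$
The function $\im\tau/|c\tau+d|^2$ is positive and harmonic, so the path reaches
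the horoball at $-d/c$ with probability at most $m_{c,d}/y$. Hence
$0<|c|<e^{\sqrt s}$ has probability $O(s^{-1/2})$.

The map $\tau\mapsto-1/(c(c\tau+d))$ sends $\tau_0$ to a point of the unit half disk
with imaginary part $m_{c,d}$. The image path reaches modulus $\Lambda$ with
probability $O(m_{c,d}/\Lambda)$. Thus the event that $k>\Lambda$ and
$0<|c|\le e^{s^2}$ has probability $O(s^2/\Lambda)$. Finally, $|c|>e^{s^2}$ implies
$G>s^2$, which has probability $O(1/s)$. This completes (1).

The path reaches $\im\tau=y$ with probability at most $y_0/y$. To exit at a finite
cusp it must reach $\im\tau=1$ before $\im\tau=y$, which has probability
$(y-y_0)/(y-1)$. This proves (4).
\end{proof}

\subsection*{Leading curves}
After an active move, $F$ is close to a scalar function times a single vector. We
now show that the direction of this vector is inherited by the next adjacent move.

\begin{definition}
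Let $Z\supset Y_i$ be one of $L,L^+,R,R^+,S$. We say that $\gamma_i$ \emph{leads}
$Z$ if $F(\gamma_i)\ne0$ and there is a function $\chi$ such that, for all curves
$\delta$ in $Z$,
$$
0\le\chi(\delta)\le e^{s^{1/3}}|\delta|,\qquad
|F(\delta)-\chi(\delta)F(\gamma_i)|\le e^{-s^{2/5}}|F(\gamma_i)|\,|\delta|.
$$
\end{definition}

\begin{lemma}\label{Lem:Lead}
Suppose that $\gamma_i$ leads $Z$ for the composition of $F$ with some multitwist
of size $\Lambda^2$. Let $|i-j|\le1$ and $Y_j\subset Z$, and let $F'$ be the result
of an active move at $j$. Then
\begin{enumerate}
\item $2\log|F'(\gamma_j)|=2\log|F(\gamma_i)|+G+O(s^{1/3})$,
\item the angle between $F'(\gamma_j)$ and $F(\gamma_i)$ is at most $e^{-s^{1/3}}$,
\item $\|F'\|_S\le\Lambda^{O(1)}\big(|F'(\gamma_j)|+\|F\|_S\big)$, and
\item $\gamma_j$ leads $Z$ for $F'$. It also leads $S$ if
$\|F\|_S\le e^{O(s^{1/3})}|F(\gamma_i)|$.
\end{enumerate}
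Part (4) remains true after a further multitwist of size $\Lambda^2$, and with any
parameter in $[s,2s]$ in place of $s$.
\end{lemma}

\begin{proof}
We have $F'(\gamma_j)=F(\gamma')$ and
$$
|F(\gamma_i)|\lesssim\|F\|_{Y_j}\le\|F\|_Z\lesssim
\Lambda^2e^{s^{1/3}}|F(\gamma_i)|.
$$
Together with \eqref{Eq:Active}, this gives (1). The distance from $F(\gamma')$ to
the ray through $F(\gamma_i)$ is
$O(\Lambda^2e^{-s^{2/5}}|F(\gamma_i)||\gamma'|)$. By \eqref{Eq:Active}, the angle
in (2) is therefore $O(\Lambda^4e^{-s^{2/5}})$.

Apply Lemma~\ref{Lem:RankOne} to both coordinates of $F$. For $Z'=Z$ or $S$ and
for $\delta$ in $Z'$, it gives
$$
F'(\delta)=\chi'(\delta)F'(\gamma_j)+O\big(\Lambda\|F\|_{Z'}|\delta|\big),
\qquad0\le\chi'(\delta)\lesssim\Lambda|\delta|.
$$
This proves (3). In both cases of (4), part (1) and $G\ge2\sqrt s$ show that the
error is at most $e^{-\sqrt s/2}|F'(\gamma_j)||\delta|$. These bounds leave room for
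a further factor $O(\Lambda^2)$ and for the change of parameter.
\end{proof}

\section{The Main Theorem}

The following statement contains Theorem~\ref{Thm:A} as the case of the identity
cover.

\begin{theorem}\label{Thm:Main}
Let $\pi\colon\Sigma\to S$ be a cover. Every holomorphic map $\D\to\calT(S)$ is a
locally uniform limit of holomorphic maps $f$, with the same value at the origin,
for which $\pi^*\circ f$ is wild.
\end{theorem}

We first define the sets to be used in Proposition~\ref{Prop:Assemble}. Fix a small
angle $\vartheta>0$. For large $n$, put
$$
s=n^{100},\qquad M=n^4,\qquad H=n^{105}/1000.
$$
For odd $n$, let $U_n$ be the set of points represented by positions such that
\begin{enumerate}
\item[(a)] the heights differ by less than $1$ from $(7s,s/2,H,H,s/2,7s)$,
\item[(b)] $F(\gamma_1)$ and $F(\gamma_6)$ make angles of at most
$\vartheta(1-1/n)$ with $(1,0)$ and $(0,1)$ respectively, and
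\item[(c)] $\gamma_6$ leads $S$, $\gamma_1$ leads $L^+$, and
$\Delta=2\log\big(|F(\gamma_6)|/|F(\gamma_1)|\big)$ lies in $[0,Ms/5]$.
\end{enumerate}
For even $n$, replace (c) by its mirror image. Conditions (b) and (c) involve only
$\phi$, so $U_n$ is open.

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
By Proposition~\ref{Prop:Stage} below, Proposition~\ref{Prop:Assemble} applies to
these sets. In view of Lemma~\ref{Lem:Criterion}, it suffices to prove the
following for large $n$. If $\phi_0\in\Mod(S)$ and $X\in\phi_0U_n$, then
$$
\ell_{\pi^*X}(\pi^*\phi_0\gamma_6)\big/\ell_{\pi^*X}(\pi^*\phi_0\gamma_1)
$$
is less than $1/2$ for even $n$ and greater than $2$ for odd $n$.

By symmetry, let $n$ be even. Write $X=\phi_0\phi X(w)$, and put
$\alpha=\phi^{-1}\gamma_1$ and $\beta=\phi^{-1}\gamma_6$. We must compare the lifts
of $\alpha$ and $\beta$ to a cover of $X(w)$. This cover is obtained from $\pi$ by a
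change of marking, so it is one of finitely many and our constants will be uniform.
Denote lifts by a tilde and length on this cover by $\ell$.

Write $F(\gamma_1)=(a,ra)$, where $r\le\tan\vartheta$. Since $\gamma_1$ leads $S$,
$$
|\I(\beta,\delta)-r\I(\alpha,\delta)|\lesssim e^{-s^{2/5}}a\,|\delta|
$$
for all curves $\delta$ on $S$. By \eqref{Eq:Lipschitz}, the same holds for
$\tilde\beta$, $\tilde\alpha$ and all curves on the cover.

Radial stretching shows that $X(w)$ lies within \Teich distance $O(\log s)$ of a
fixed point. So lengths on the cover differ from reference lengths by a factor
$s^{O(1)}$, and the curves of a short marking have length at most $s^{O(1)}$ in
both metrics. Now \eqref{Eq:Marking} gives
$$
\ell(\tilde\beta)\lesssim r\,\ell(\tilde\alpha)+s^{O(1)}e^{-s^{2/5}}a,
\qquad\text{while}\qquad\ell(\tilde\alpha)\ge s^{-O(1)}a.
$$
The ratio is thus $O(\tan\vartheta)+o(1)$. It is less than $1/2$ if $\vartheta$ is
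small enough.
\end{proof}

\begin{proposition}\label{Prop:Stage}
For all large $n$, the set $U_n$ is non-empty and
$$
\omega(\cdot,U_{n+1})\ge1-O(n^{-2})\qquad\text{on }U_n.
$$
\end{proposition}

\begin{proof}
By symmetry, let $n$ be odd. We describe a sequence of $O(n^6)$ moves that carries
a point of $U_n$ into $U_{n+1}$ with probability $1-O(n^{-2})$. The estimate then
follows from Theorem~\ref{Thm:Poletsky} and repeated use of \eqref{Eq:Super}.

Call the moves $(j,t)$ with $j=3,4$ \emph{middle} moves, and the others \emph{side}
moves. Before each side move at $j$ we lower $h_j$ to $h_*$. A \emph{long cycle} on
the left consists of the moves
$$
(2,6s),\quad(1,11s),\quad(2,26s),\quad(3,51s).
$$
A \emph{short cycle} consists of the first two of these. Cycles on the right are
their mirror images. We proceed in five phases.
\begin{enumerate}
\item[I.] Perform $M$ long cycles on the left. Let $J_L$ be the sum of the variables
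$G$ of their middle moves.
\item[II.] Perform $M$ long cycles on the right, and define $J_R$ in the same way.
\item[III.] Perform $k_R=\lceil(J_L+Ms/10)/(17s)\rceil$ short cycles on the right.
\item[IV.] Perform $k_L=\lceil(J_R+\Delta+Ms/5)/(17s)\rceil$ short cycles on the
left.
\item[V.] Lower all heights to the values prescribed for $U_{n+1}$.
\end{enumerate}
We abandon the sequence as soon as one of the following happens:
\begin{itemize}
\item a move fails, or a side move is idle,
\item a second middle move is active,
\item the running sum of $G$ over the middle moves exceeds $n^2Ms$, or
\item the running sum of $G-t$ over the left side moves, or over the right side
moves, exceeds $Ms/100$ in absolute value.
\end{itemize}
By the third rule, the number of moves is at most $K=O(n^2M)=O(n^6)$.

\subsection*{The heights}
The accumulated errors are $O(K)$, which is much less than $s$. In units of $s$, a
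long cycle on the left has the following effect.
$$
\begin{array}{c|cccc}
\text{move}&\text{new }h_1&\text{new }h_2&\text{change in }h_3&\text{change in }h_4\\
\hline
(2,6s)&\ge1&12&-6&0\\
(1,11s)&33&1&0&0\\
(2,26s)&7&52&-26&0\\
(3,51s)&7&1&102&-69+6G/(17s)
\end{array}
$$
Both kinds of cycle end with $h_1\ge7s-O(K)$, so the next cycle can begin. After
Phase~II,
$$
h_3=H+Ms+\tfrac6{17}J_R+O(K),\qquad h_4=H+Ms+\tfrac6{17}J_L+O(K).
$$
Phases~III and~IV subtract $6sk_R$ from $h_4$ and $6sk_L$ from $h_3$. The terms in
$J_L$ and $J_R$ cancel. Since $\Delta\le Ms/5$, both heights finish above
$$
H+Ms-\tfrac6{17}\cdot\tfrac25Ms-O(s)>H+Ms/2.
$$
The next value of $H$ is $H+(0.105+o(1))Ms$, and the next value of $s$ is
$(1+o(1))s$. Hence Phase~V is possible. At all times $H/2\le h_3,h_4\le s^2$, and
the table shows that the remaining hypotheses of Proposition~\ref{Prop:Move} hold.

\subsection*{The probability of finishing}
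The first rule is triggered with probability $O(Ks^{-1/2})$. Given the past, a
middle move is active with probability $O(s/H)$. So the second rule is triggered
with probability $O((Ms/H)^2)=O(n^{-2})$. Markov's inequality gives the same bound
for the third.

For a side move, $G-t$ has conditional mean $O(1)$ and conditional variance
$O(s^2)$. By the maximal inequality for martingales, the fourth rule is triggered
with probability $O(K/M^2)=O(n^{-2})$. From now on, assume that the sequence is
completed.

\subsection*{The leading curves}
Let the \emph{left leader} be $\gamma_j$, where $j\le3$ is the index of the latest
active move on the left. Initially it is $\gamma_1$. Let $x_L$ be twice the
logarithm of the norm of its $F$--vector. Define the right leader and $x_R$ in the
same way. Consecutive leaders on one side have equal or adjacent indices.

We check that Lemma~\ref{Lem:Lead} applies to every active move. A move on one side
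acts on the curves of the opposite subsurface $L$ or $R$ by a multitwist of size
$O(\Lambda)$. The same is true for the opposite $L^+$ or $R^+$, unless it is an
active middle move. Any product of these multitwists has size
$O(K\Lambda)\le\Lambda^2$. We can therefore use $Z=L^+$ on the left and $Z=R^+$ on
the right, up to and including the first active middle move. After that, the side
which made this move keeps its subsurface, and the other side uses $L$ or $R$.
This suffices because no second middle move is active.

By part (2) of the lemma, the vector of each leader turns through a total angle of
at most $Ke^{-s^{1/3}}$. The final leaders are $\gamma_1$ and $\gamma_6$, so (b)
holds for $n+1$. By part (1), an active move increases $x_L$ or $x_R$ by
$G+O(s^{1/3})>0$. Since $Ks^{1/4}\le s^{1/3}$, part (3) shows that at all times
\begin{equation}\label{Eq:Global}
2\log\|F\|_S\le\max(x_L,x_R)+O(s^{1/3}).
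\end{equation}

The side moves of Phase~I and those of Phase~II have the same total $t$, and a short
cycle has total $t$ equal to $17s$. By the fourth rule, up to errors of at most
$Ms/50+O(s)$,
\begin{align*}
x_R-x_L&=\Delta+J_R+Ms/10&&\text{at the end of Phase~III},\\
x_L-x_R&=Ms/10&&\text{at the end of Phase~IV}.
\end{align*}
The same estimates hold just before the last move of each of these phases. So, by
\eqref{Eq:Global} and part (4) of the lemma, $\gamma_6$ leads $S$ after Phase~III
and $\gamma_1$ leads $S$ after Phase~IV. The moves of Phases~IV and~V act on $R^+$
only by multitwists. By the last sentence of the lemma, at the end $\gamma_6$ leads
$R^+$ and $\gamma_1$ leads $S$, for the next value of $s$. Since
$0\le x_L-x_R\le Ms/5$, the final point lies in $U_{n+1}$.

\subsection*{A starting point}
It remains to find a point of $U_n$ for one large odd $n$. Take
$\phi=\hat g\hat g'$, where $\hat g$ is supported in $Y_1$ and $\hat g'$ in $Y_6$,
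with lower left entries $c=\lceil e^s\rceil$ and $c'=\lceil e^{2s}\rceil$. Then
$F(\gamma_1)=(2c,0)$ and $F(\gamma_6)=(0,2c')$. Lemma~\ref{Lem:RankOne} gives
$$
F(\delta)=\big(2c\,\chi(\delta),\ 2c'\chi'(\delta)\big)+O(|\delta|),
$$
with $0\le\chi(\delta),\chi'(\delta)\lesssim|\delta|$. The second coordinate of $F$
vanishes on the curves of $L^+$. Hence (b) and (c) hold, and we choose $w$ to
satisfy (a).
\end{proof}

\section{The Non-Uniquely Ergodic Points Are Not Pluripolar}

\begin{proof}[Proof of Theorem~\ref{Thm:C}]
Let $u$ be a plurisubharmonic function on $\C^6$ that equals $-\infty$ on the set
in question. Given $X\in\calT(S)$, use Theorem~\ref{Thm:A} to choose a wild map $f$
with $f(0)=X$. The function $u\circ f$ is bounded above. By upper semicontinuity,
it tends to $-\infty$ along almost every radius. The sub-mean value inequality and
Fatou's lemma give
$$
u(X)\le\limsup_{r\to1}\int_{\partial\D}u(f(r\zeta))\,d\zeta=-\infty.
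$$
Thus $u=-\infty$ on an open set, and hence everywhere.
\end{proof}

\section{Examples on Closed Surfaces}

\begin{proof}[Proof of Theorem~\ref{Thm:B}]
By Theorem~\ref{Thm:Main}, we need a cover of $S$ of the given genus in which every
preimage of every puncture is ramified. Write the genus as $3d+k$, with $d\ge2$ and
$0\le k\le2$. Let $\Sigma_3$ be the double cover of the sphere branched over eight
of the nine punctures. It has genus three.

Over a closed orientable surface of positive genus, any branching data with even
total branching are realized by a connected cover \cite{Husemoller,EKS}. Choose a
cover $\Sigma\to\Sigma_3$ of degree $d$ that is totally ramified over the two
preimages of the ninth puncture, simply branched over $2k$ of the Weierstrass
points, and unbranched elsewhere. Its Euler characteristic is
$$
-4d-2(d-1)-2k=2-2(3d+k),
$$
so it has the required genus. The composite map to the sphere is ramified at every
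point over the nine punctures and nowhere else.
\end{proof}

\end{document}
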